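\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Coro}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Undecidability of Lyapunov stability for elliptic equilibria of polynomial Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether an elliptic equilibrium of a polynomial Hamiltonian with rational coefficients is Lyapunov stable. This answers, for Hamiltonian systems, Arnold's question on the decidability of stability. More precisely:
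\begin{itemize}
\item[$i)$] To every Diophantine equation we attach an explicit polynomial Hamiltonian whose equilibrium is stable if and only if the equation has no solution.
\item[$ii)$] Stability is undecidable in $16$ degrees of freedom, with bounded degree and a fixed quadratic part whose frequencies are all $\pm1$.
\item[$iii)$] The stability of some of these equilibria can be neither proved nor refuted in ZFC, provided that ZFC is sound.
\end{itemize}
\end{abstract}

\section{Introduction}

Consider on $\R^{2d}$ the equations $\dot q=\partial_pH$, $\dot p=-\partial_qH$, where $H$ is a polynomial of the form
\begin{equation}\tag{$*$}\label{HH}
H(q,p)=\langle\omega,I\rangle+O(|(q,p)|^3),\qquad I_j=\tfrac12(q_j^2+p_j^2),
\end{equation}
and no $\omega_j$ vanishes. The origin is an elliptic equilibrium: the linearized flow is a product of rotations. If the $\omega_j$ have the same sign, conservation of energy makes the origin Lyapunov stable. Otherwise the answer depends on the nonlinear terms, and a long list of criteria has been developed to treat one degenerate case after another.

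Arnold asked whether stability can be decided by an algorithm, for polynomial vector fields of a fixed degree with rational coefficients \cite{A76}. We show that it cannot, even for the Hamiltonians \eqref{HH}.

The construction rests on the mechanism that Farr\'e and Fayad \cite{FF} used to build unstable analytic invariant tori. Their Hamiltonians are
$$\langle\omega(s),r\rangle-\sum_j\phi_j(s)\sin(2\pi\langle k_j,\tilde\theta\rangle),$$
where the action $s$ is conserved and serves as a parameter. The frequency $\omega(s)$ meets infinitely many resonances in every neighbourhood of $s=0$, and at each of them one harmonic produces a drift.

We use this passage through resonances as an exhaustive search. Each resonance tests finitely many candidate solutions of a Diophantine equation, and produces a drift only if one of them succeeds. Our Hamiltonians have the form
\begin{equation}\label{form}
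H=\langle\omega,I\rangle+Z(s)\big[K^3+\eps D\,(K-\eps f)\big],\qquad K=a-2\mu J
\end{equation}
(complete definitions are in Section \ref{sec.constructions}). Here $s$ is a vector of conserved actions, on which $\eps$ and $\mu$ depend, and $a,J$ are two further actions with angles $\theta,\varphi$. Three features are added to the mechanism of \cite{FF}.
\begin{itemize}
\item[$i)$] The frequency $\mu$ depends on a \emph{ratio} of conserved actions. Each resonance $\mu=n$ is therefore met arbitrarily close to the origin, and one successful test is enough for instability.
\item[$ii)$] A polynomial has finitely many harmonics. We take for $f$ a rational function built from Poisson kernels, and for $D$ its denominator. Near the zero energy level, the factor $D$ acts essentially as a change of time. At $\mu=n$ the resonant harmonic of $f$ is an exponential sum, which competes with a twist coefficient that we can prescribe.
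\item[$iii)$] If all the tests fail, every orbit near the origin has to be confined, on every energy level and uniformly in $\mu$. The term $K^3$ makes $K$ almost constant along all these orbits. This reduces the problem to Moser's small twist theorem.
\end{itemize}

\section{Notations}\label{sec.notations}

\begin{itemize}
\item We let $\N=\{0,1,2,\dots\}$ and $\T=\R/2\pi\Z$.

\item The origin is \emph{stable} if, for each of its neighbourhoods, all forward orbits starting close enough to the origin stay in that neighbourhood. Otherwise it is \emph{unstable}.

\item We write $z_j=q_j-ip_j=\sqrt{2I_j}\,e^{i\vartheta_j}$, so that $\dot\vartheta_j=\partial_{I_j}H$ and $\dot I_j=-\partial_{\vartheta_j}H$.

\item The first four degrees of freedom are grouped in two pairs:
$$a=\tfrac12(I_1+I_2),\quad \ell=\tfrac12(I_1-I_2),\quad \zeta=\tfrac12z_1z_2=\sqrt{a^2-\ell^2}\,e^{i\theta},$$
$$J=\tfrac12(I_3+I_4),\quad \ell'=\tfrac12(I_3-I_4),\quad \xi=\tfrac12z_3z_4=\sqrt{J^2-\ell'^2}\,e^{i\varphi}.$$
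A Hamiltonian that is a function of $a,J,\zeta,\xi$ preserves $\ell$ and $\ell'$. For fixed $\ell,\ell'$, its equations in the region $a>|\ell|$, $J>|\ell'|$ are Hamilton's equations in the conjugate pairs $(\theta,a)$ and $(\varphi,J)$.

\item We fix $m\ge2$ and take $d=m+6$. The remaining actions are denoted by $s_j=I_{5+j}$, $0\le j\le m+1$.

\item For a function $V(A,\chi)$ on an annulus in $\R\times\T$, we let $X_V=(\partial_\chi V,-\partial_AV)$ and denote its flow by $\Phi^\tau_V$. An \emph{essential curve} is a simple closed curve that goes around the annulus.
\end{itemize}

\section{A brief reminder on Diophantine sets and invariant curves}

The proofs use two classical theorems.

\subsection{Hilbert's tenth problem}

By the work of Davis, Putnam, Robinson and Matiyasevich, recursively enumerable sets are Diophantine. We use Matiyasevich's version with nine unknowns, whose proof is published in \cite{J}.

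\begin{Main}\label{th.M}
For every recursively enumerable set $\mathcal E$ of positive integers there is $P\in\Z[k,v_1,\dots,v_9]$ such that a positive integer $k$ belongs to $\mathcal E$ if and only if $P(k,\cdot)$ has a zero in $\N^9$.
\end{Main}

\subsection{Small twist maps}

\begin{Main}[Moser \cite{Mo}, {\cite[\S\S32--34]{SM}}]\label{th.twist}
Let $Y$ be a compact interval of positive length, $\mathcal U$ a complex neighbourhood of $Y\times\T$, and $\varpi$ a real analytic function with $\varpi'\neq0$ on $Y$. There is $c>0$ with the following property. Let $\alpha\in\R$, $0<\nu\le1$ and
$$T(y,\chi)=\big(y+\nu G_1(y,\chi),\ \chi+\alpha+\nu\varpi(y)+\nu G_2(y,\chi)\big),$$
where $G_1,G_2$ are real holomorphic and bounded by $c$ on $\mathcal U$. If every essential curve in $Y\times\T$ meets its image, then $T$ has an invariant essential curve in $Y\times\T$.
\end{Main}

It matters to us that $c$ depends neither on $\nu$ nor on $\alpha$. The usual form of the statement is recovered by taking $\varpi(y)+\alpha/\nu$ as radial variable. A translation of that variable does not affect the smallness condition.

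\section{Statement of the main results}

\subsection{Lyapunov stability and Diophantine equations}

In two degrees of freedom, the stability of a resonant equilibrium is usually settled by comparing a twist coefficient with the size of a resonant term, as in the criteria of Markeev \cite{Ma} and Cabral and Meyer \cite{CM}. In higher dimension much less is known. Conserved actions were used as parameters in \cite{EFK,FF} to construct unstable tori, and by Fayad \cite{F} to construct the first unstable non-resonant analytic equilibria. The same device appears in the recent density theorem of \cite{FPSS}. These examples are not polynomials, and the resonant terms are chosen so as to produce instability. In the next theorem the Hamiltonian is a polynomial and both outcomes are controlled.

\begin{Main}\label{th.main}
Let $P\in\Z[v_1,\dots,v_{m-1}]$ have degree at most $g$, where $g\ge1$, and let $d=m+6$. There is an explicit polynomial $F_P\in\Q[q,p]$, vanishing to order at least four at the origin of $\R^{2d}$, with the following property. For every $\omega\in\R^d$ such that
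\begin{equation}\label{res}
\omega_1+\omega_2=\omega_3+\omega_4=0,
\end{equation}
the origin is stable for $\langle\omega,I\rangle+F_P$ if and only if $P$ has no zero in $\N^{m-1}$.

For fixed $m$ and $g$, the degree of $F_P$ is bounded, and its coefficients are polynomials over $\Q$ in those of $P$.
\end{Main}

\begin{remark}
These Hamiltonians have $d-2$ independent quadratic integrals in involution, namely $\ell$, $\ell'$ and the $s_j$. They are thus families of systems with two degrees of freedom. In the stable case the orbits are confined by invariant tori.
\end{remark}

\subsection{Arnold's problem}

For general vector fields, Arnold \cite{A70} proved that stability has no algebraic criterion, and Ilyashenko \cite{I} that it has no analytic one. Neither result excludes an algorithm, which led to the question in \cite{A76}. The negative answer of da Costa and Doria \cite{DD} concerns systems presented by expressions involving transcendental functions, and not by a list of rational coefficients. For the latter input, NP-hardness was proved in \cite{AMT}. Undecidable questions about a single orbit of a smooth Hamiltonian system appear in \cite{T}.

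We recall that undecidability for homogeneous polynomial vector fields, of some large dimension and degree, has recently been announced by M.~Korda. We quote this from memory and have not been able to verify it. Nothing below depends on it, and we claim no priority for general vector fields.

A result for general vector fields does not settle the Hamiltonian problem. Hamiltonian flows have no attractors with which to correct errors, and the lift $\langle p,X(q)\rangle$ of a stable field $X$ need not be stable: for $X(q)=-q^3$ the momentum is unbounded.

\begin{Main}\label{th.undec}
Let $d=16$ and $\omega=(1,-1,1,-1,1,\dots,1)$. There is a polynomial $F\in\Q[k,q,p]$, vanishing to order at least four at $(q,p)=0$, such that the set of positive integers $k$ for which the origin is stable for
$$H_k=\langle\omega,I\rangle+F(k,q,p)$$
is not recursively enumerable.

In particular, for some fixed degree, no algorithm decides the Lyapunov stability of the origin for the Hamiltonians \eqref{HH} with rational coefficients and $16$ degrees of freedom.
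\end{Main}

\begin{remark}
The two resonances \eqref{res} are essential to the construction. We do not know whether stability is decidable for non-resonant frequencies, nor what the least possible number of degrees of freedom is.
\end{remark}

\subsection{Unprovable stability}

By Theorem \ref{th.undec}, any effective list of checkable sufficient conditions for stability misses some stable $H_k$. The same argument applies to formal proofs.

\begin{Coro}\label{cor}
Suppose that ZFC proves no false statement of the form ``$H_k$ is stable'' or ``$H_k$ is unstable''. Then there is $k$ for which it proves neither.
\end{Coro}

\begin{remark}
The Riemann hypothesis is equivalent to the unsolvability of a particular Diophantine equation \cite{DMR}. By Theorem \ref{th.main}, it is equivalent to the stability of a particular elliptic equilibrium of a polynomial Hamiltonian.
\end{remark}

\section{Constructions}\label{sec.constructions}

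We first define Hamiltonians on $\R^8$ that depend on parameters
$$\eps>0,\qquad \mu\ge1,\qquad t=(t_1,\dots,t_m)\in[0,1]^m.$$
Let $\theta_0=0$ and $c_0=1$. For $1\le j\le m$ and integers $n\ge1$, let
$$\theta_j=\arctan t_j,\qquad c_j=e^{2i\theta_j}=\frac{1+it_j}{1-it_j},\qquad S(n,t)=\sum_{j=0}^mc_j^{\,n}.$$
A \emph{threshold} is an element $\kappa\in\Q[\mu,\mu^{-1},t]$ with $\kappa\ge1$ on $[1,\infty)\times[0,1]^m$. Given a threshold, put
$$D_j=|(1+a)\zeta-c_j\bar\zeta|^2,\qquad D=\prod_{j=0}^mD_j,\qquad b=\sum_{j=0}^m\frac{a(2+a)|\zeta|^2}{D_j},$$
$$K=a-2\mu J,\qquad f=\kappa(\mu,t)\,a^2+2\mu\,a\,b\,\re\xi,$$
and
\begin{equation}\label{cH}
\cH=K^3+\eps D\,(K-\eps f).
\end{equation}
Since $Db$ is a polynomial on $\R^8$, so is $\cH$. The function $b$ is a sum of Poisson kernels:
\begin{equation}\label{poisson}
b(a,\theta)=\sum_{j=0}^m\sum_{n\in\Z}(1+a)^{-|n|}e^{2in(\theta-\theta_j)}.
\end{equation}

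We now let the conserved actions choose the parameters. Let $N\ge0$ be an integer that bounds the degree of $\kappa$ in $\mu$. For $s_0>0$ set
\begin{equation}\label{param}
\eps=s_0^{2N+3},\qquad \mu=1+\frac{s_{m+1}}{s_0},\qquad t_j=\frac{s_j}{s_0+s_j}\quad(1\le j\le m).
\end{equation}
The denominators of $\mu^{\pm1}$, $t_j$, $\re c_j$ and $\im c_j$ all divide
$$Z_0(s)=s_0(s_0+s_{m+1})\prod_{j=1}^m(s_0+s_j)\big((s_0+s_j)^2+s_j^2\big).$$
Hence there is a power $Z$ of $Z_0$, with exponent depending only on $m$ and on bounds for the degrees of $\kappa$, such that
\begin{equation}\label{F}
F=Z(s)\,\cH
\end{equation}
is an element of $\Q[q,p]$ divisible by $s_0^2$. Theorem \ref{th.main} splits into a dynamical statement and an arithmetic one.

\begin{theorem}\label{th1}
Let $\kappa$ be a threshold, let $\omega$ satisfy \eqref{res}, and let $H=\langle\omega,I\rangle+F$.

\noindent a) If $|S(n,t)|<\kappa(n,t)$ for all integers $n\ge1$ and all $t\in[0,1]^m$, then the origin is stable.

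\noindent b) If $|S(n,t)|>\kappa(n,t)$ for some integer $n\ge1$ and some $t\in[0,1)^m$, then the origin is unstable.
\end{theorem}

Let $P$ be as in Theorem \ref{th.main}, and let $P_1,\dots,P_L$ be its coefficients on all the monomials of degree at most $g$. Put $\|P\|=\sum|P_i|$ and
$$B=16+2^gg^2L\sum_iP_i^2\ \ge\ 16+2^gg^2\|P\|^2.$$
For $x\in\R^m$, with Euclidean norm $|x|$, define the homogeneous polynomial
$$P^h(x)=x_m^g\,P(x_1/x_m,\dots,x_{m-1}/x_m).$$
With $x=\mu t$, let
\begin{equation}\label{kappa}
Q=P^h(x)^2+(x_m-3)^2+\frac{B(1+|x|^2)^g}{\mu},\qquad \kappa_P=m+1+\frac{Q-1}{\mu}.
\end{equation}
Since $\kappa_P\ge m$, it is a threshold, and we take $N=2g$ for it.

\begin{theorem}\label{th2}
If $P$ has no zero in $\N^{m-1}$, then $\kappa_P$ satisfies the hypothesis of Theorem \ref{th1} a). Otherwise it satisfies the hypothesis of Theorem \ref{th1} b).
\end{theorem}

\section{Proofs}

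\subsection{The arithmetic test}

The passage from an equation in integers to a trigonometric inequality follows Richardson \cite{R}. The device of replacing $\pi$ by an extra unknown, here $x_m$, is also known; see \cite{L}.

\begin{proof}[Proof of Theorem \ref{th2}]
Suppose that $P(v)=0$ with $v\in\N^{m-1}$. Put $v_m=1$ and $t_j=\tan(\pi v_j/n)$. For large $n$ we have $t\in[0,1)^m$ and $S(n,t)=m+1$. Also $x_j=nt_j\to\pi v_j$, so $Q\to(\pi-3)^2<1$. Thus $\kappa_P(n,t)<|S(n,t)|$ for large $n$.

Conversely, suppose that $|S(n,t)|\ge\kappa_P(n,t)$ for some $n\ge1$ and $t\in[0,1]^m$. We must find a zero of $P$. Since $|S|\le m+1$, we have $Q\le1$. Hence $x=nt$ satisfies
\begin{equation}\label{xbounds}
|P^h(x)|\le1,\qquad 2\le x_m\le4,\qquad n\ge B(1+|x|^2)^g.
\end{equation}
Since $|S|\ge m+1-1/n$, we have $2|\cos n\theta_j|=|1+c_j^n|\ge2-1/n$ for every $j\ge1$. Thus $\sin^2n\theta_j\le1/n$, and there are $v_j\in\N$ with $|n\theta_j-\pi v_j|\le\frac\pi2n^{-1/2}$. Moreover
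$$|x_j-n\theta_j|\le \frac{nt_j^3}{3}=\frac{x_j^3}{3n^2}\le\frac13n^{-1/2}.$$
Therefore $|x_j-\pi v_j|\le2n^{-1/2}\le\frac12$, which forces $v_m=1$. By the mean value theorem and \eqref{xbounds},
$$|P^h(x)-\pi^gP(v_1,\dots,v_{m-1})|\le g\|P\|\big(2(1+|x|^2)\big)^{(g-1)/2}\cdot2n^{-1/2}\le2.$$
So the integer $P(v_1,\dots,v_{m-1})$ has modulus at most $3/\pi^g<1$, and it vanishes.
\end{proof}

\subsection{Freezing the parameters}\label{sec.freeze}

The flow of $H$ preserves $s$. On $\{s_0=0\}$ it is the linear flow of $\langle\omega,I\rangle$. By \eqref{res}, $\langle\omega,I\rangle$ is a combination of $\ell,\ell'$ and the $s_j$, so it commutes with $F$ and its flow preserves $a$ and $J$. Hence, for $s_0>0$, the actions $a$ and $J$ evolve as under the flow of $\cH$ with the parameters \eqref{param}, time being multiplied by the constant $Z(s)>0$.

For small $s$ we have $\mu\le2/s_0$ and $\kappa=O(\mu^N)$. Thus, as $s\to0$,
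\begin{equation}\label{adm}
\eps\mu^2\kappa^2\to0.
\end{equation}

From now on we work with sequences of parameters and omit their index. Limits and the symbols $o(\cdot)$, $O(\cdot)$ refer to this index unless another limit is indicated. We label the energy level $\cH=E$ by the real number $e$ such that
$$e^3+\eps e=E,$$
and on this level we use, instead of $J$, the coordinate
$$A=2\mu J+e,\qquad\text{so that}\qquad K-e=a-A.$$
A sequence of data $(\eps,\mu,t,\ell,\ell',e)$ is called \emph{small} if it satisfies \eqref{adm} and
\begin{equation}\label{small}
\ell\to0,\qquad e=O(\mu),\qquad \limsup\,(e+2\mu|\ell'|)\le0.
\end{equation}

\begin{lemma}\label{lem.apriori}
Assume \eqref{adm}. Consider a sequence of orbit segments of $\cH$, contained in $\{a+J\le1\}$, whose initial points tend to the origin. Their data form a small sequence, and uniformly along the segments
$$A=a+o(1),\qquad J\le a/2+o(1).$$
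\end{lemma}

\begin{proof}
If $X^3+cX=Y$ with $c\ge0$, then $X$ and $Y$ have the same sign and $|X|^3\le|Y|\le(|X|+\sqrt c)^3$. Hence $|X-Y^{1/3}|\le\sqrt c$. In particular $e=E^{1/3}+o(1)$.

On $\{a+J\le1\}$ we have $0\le D=O(1)$ and $Df=O(\kappa+\mu)$. So $K^3+\eps DK=E+o(1)$ along the segments. The real cube root is uniformly continuous, so $K=E^{1/3}+o(1)$ as well. Thus $a-A=K-e=o(1)$.

In particular the initial values satisfy $A(0)=2\mu J(0)+e\to0$. Since $|\ell'|\le J(0)\to0$ and $|\ell|\le a(0)\to0$, this gives \eqref{small}. Finally $2\mu(J-J(0))=A-A(0)=a+o(1)$, and $\mu\ge1$.
\end{proof}

\subsection{The energy levels}

To treat all energy levels at once, we solve a cubic equation uniformly in a parameter $\gamma$ that ranges over the projective line $\R\cup\{\infty\}$.

\begin{lemma}\label{lem.cubic}
For $\gamma,w\in\R$ and $D>0$, the real root $X$ of $X^3+DX=\gamma^3+\gamma+Dw$ satisfies
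$$X-\gamma=\frac{\gamma\,G(\gamma,D)+w\,h(\gamma,D,w)}{1+\gamma^2},$$
where $G$ and $h$ are real analytic, including at $\gamma=\infty$. Moreover
$$G(0,D)=\frac1D-1,\qquad G(\infty,D)=\frac{1-D}3,\qquad h(0,D,0)=1.$$
For $\gamma\neq0,\infty$, the function $G(\gamma,\cdot)$ is bounded and strictly decreasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
Let $X_0$ be the root for $w=0$. Subtracting the equations gives the formula with
$$G=\frac{(1-D)(1+\gamma^2)}{X_0^2+X_0\gamma+\gamma^2+D},\qquad h=\frac{D(1+\gamma^2)}{X^2+XX_0+X_0^2+D}.$$
The root is simple, hence analytic for finite $\gamma$. The quotient $Y=X/\gamma$ solves
$$Y^3+\gamma^{-2}DY=1+\gamma^{-2}+\gamma^{-3}Dw.$$
So it is analytic at $\gamma=\infty$, where it equals $1$. This gives the analyticity of $G$ and $h$, and the stated values follow by substitution. For $\gamma\ne0,\infty$ and $w=0$, the same equation shows that $Y$ is positive, bounded and strictly decreasing in $D$, and $G=(1+\gamma^2)(Y-1)$.
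\end{proof}

Given a small sequence, let $\delta\in[-\frac12,\frac12]$ be such that $\mu-\delta\in\Z$, and put
$$\gamma=\frac e{\sqrt\eps},\quad \sigma=\frac{e}{|e|+\eps\kappa},\quad \rho=\frac{\eps\kappa}{|e|+\eps\kappa},\quad \eta=\frac{|e|+\eps\kappa}{1+\gamma^2},\quad \nu=2\mu\eta.$$
We have $|\sigma|+\rho=1$ and $0<\eta\le\sqrt\eps+\eps\kappa$. Hence $\nu\to0$ by \eqref{adm}.

We call the sequence \emph{convergent} if $t,\sigma,\rho,\delta$ converge, $\mu$ and $\kappa$ converge in $[1,\infty]$, and $\gamma$ converges in $\R\cup\{\infty\}$. Every small sequence has a convergent subsequence. Limits are marked by a star. If $\rho_*>0$ then $e=O(\eps\kappa)$, so that
\begin{equation}\label{rho}
\rho_*>0\quad\Longrightarrow\quad e\to0\ \text{ and }\ \gamma_*=0.
\end{equation}
We write $b_*$ and $D_*$ for the functions $b$ and $D$ with $t=t_*$ and $\ell=0$. Thus
\begin{equation}\label{Dstar}
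D_*(A,\theta)=A^{2m+2}\prod_{j=0}^m\big|(1+A)e^{2i\theta}-c_{j*}\big|^2,
\end{equation}
and every factor is positive and increasing in $A>0$.

\begin{proposition}\label{prop.graph}
Consider a convergent small sequence and a compact interval $W\subset(0,\infty)$. There is $r_0>0$ such that, far enough in the sequence, the set $\{\cH=E,\ A\in W,\ |a-A|\le r_0\}$ is a graph
\begin{equation}\label{graph}
a=A+\eta\,U(A,\theta,\varphi),\qquad (A,\theta,\varphi)\in W\times\T^2.
\end{equation}
The functions $U$ are $\pi$-periodic in $\theta$. They are holomorphic on a fixed complex neighbourhood of $W\times\T^2$, where they converge uniformly to
$$U_*=\sigma_*\,G\big(\gamma_*,D_*(A,\theta)\big)+\rho_*A^2\big(1+\kappa_*^{-1}b_*(A,\theta)\cos\varphi\big).$$
\end{proposition}

\begin{proof}
Put $e_\pm=e\pm2\mu|\ell'|$. Then $2\mu|\xi|=R(A):=\sqrt{(A-e_+)(A-e_-)}$, and
$$f=\kappa a^2+a\,b(a,\theta)R(A)\cos\varphi.$$
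By \eqref{small} we have $e_-\le e_+\le o(1)$. Since $e_++e_-=2e$, it follows that $|e_\pm|\le2|e|+o(1)$. So $J>|\ell'|$ for $A\in W$, and $R$ is holomorphic and $O(1+|e|)$ on a fixed complex neighbourhood of $W$. If $e\to0$, then $R(A)\to A$ there.

Let $(A,\theta,\varphi)$ vary in a small fixed complex neighbourhood of $W\times\T^2$, and let $u=a-A$ be complex with $|u|\le2r_0$, where $r_0$ is small. Then $b$ is bounded, $D$ stays near a compact subset of $(0,\infty)$, and $\sqrt\eps f=O(\sqrt\eps\kappa\mu)\to0$.

Divided by $\eps^{3/2}$, the equation $\cH=E$ is the cubic equation of Lemma \ref{lem.cubic}, with $X=K/\sqrt\eps$ and $w=\sqrt\eps f$. At real points it is therefore equivalent to
$$u=\eta\Psi,\qquad \Psi=\sigma\,G(\gamma,D)+\rho\,\frac f\kappa\,h(\gamma,D,\sqrt\eps f),$$
where $D$ and $f$ are evaluated at $a=A+u$. Since $\gamma$ ranges over a compact set, $\Psi$ is holomorphic on our domain if the latter is small enough.

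If $\rho_*=0$, the second term of $\Psi$ is $O(\rho+\rho|e|)=O(\rho+\eps\kappa)$ and tends to zero. If $\rho_*>0$, then by \eqref{rho} it tends to $\rho_*(a^2+\kappa_*^{-1}aA\,b_*(a,\theta)\cos\varphi)$. In both cases $\Psi$ converges uniformly to a bounded function that equals $U_*$ at $u=0$.

Since $\eta\to0$, the map $u\mapsto\eta\Psi$ is eventually a contraction of the disc $|u|\le r_0$. Its fixed point $u=\eta U$ has the stated properties.
\end{proof}

\subsection{The return map}

Differentiate $\cH=E$ along the graph \eqref{graph} with respect to $J$ and $\varphi$. Hamilton's equations then give $\dot\varphi=-\dot\theta\,\partial_Ja$ and $\dot J=\dot\theta\,\partial_\varphi a$. So on the graph the Hamiltonian vector field is $\dot\theta=\partial_a\cH$ times the vector field of the system
\begin{equation}\label{reduced}
\frac{dA}{d\theta}=\nu\,\partial_\varphi U,\qquad \frac{d\varphi}{d\theta}=-2\mu-\nu\,\partial_AU.
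\end{equation}
In particular an orbit segment that lies in the graph lies in one solution curve of \eqref{reduced}.

This system is Hamiltonian and $\pi$-periodic in $\theta$. Let $T$ be its flow map from $\theta=0$ to $\theta=\pi$. It is exact symplectic, so every essential curve meets its image.

\begin{proposition}\label{prop.return}
Consider a convergent small sequence. Uniformly on a complex neighbourhood of any compact subset of $(0,\infty)\times\T$,
$$T=\Phi^1_{2\pi\delta A}\circ\big(\mathrm{id}+\nu X_V+o(\nu)\big),\qquad V(A,\chi)=V_0(A)+\re\big(V_1(A)e^{i\chi}\big),$$
where $V$ is extended holomorphically from real arguments, and
$$V_0=\sigma_*\int_0^\pi G(\gamma_*,D_*)\,d\theta+\pi\rho_*A^2,\qquad V_1=\frac{\rho_*A^2}{\kappa_*}\int_0^\pi b_*\,e^{-2i\mu_*\theta}\,d\theta.$$
Here $V_1=0$ if $\mu_*=\infty$. If $\mu_*$ is an integer $n$, then
\begin{equation}\label{resonant}
V=V_0(A)+\pi\rho_*\,\beta\,\frac{A^2}{(1+A)^{n}}\cos(\chi-\chi_0),\qquad \beta=\frac{|S(n,t_*)|}{\kappa(n,t_*)},
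\end{equation}
for some constant $\chi_0$.
\end{proposition}

\begin{proof}
In the variables $A$ and $\chi=\varphi+2\mu\theta$, the system \eqref{reduced} has Hamiltonian $\nu U(A,\theta,\chi-2\mu\theta)$. For real $\theta$, its derivatives in $(A,\chi)$ are $O(\nu)$ on a fixed complex neighbourhood, however large $\mu$ is. Its flow map over $[0,\pi]$ is therefore $\mathrm{id}+\nu X_{\bar U}+O(\nu^2)$, where
$$\bar U(A,\chi)=\int_0^\pi U(A,\theta,\chi-2\mu\theta)\,d\theta.$$
By Proposition \ref{prop.graph}, $\bar U\to V$. When $\mu\to\infty$ this uses the Riemann--Lebesgue lemma. At $\theta=\pi$ we have $\varphi=\chi-2\pi\delta$ modulo $2\pi$, which accounts for the factor $\Phi^1_{2\pi\delta A}$. Formula \eqref{resonant} follows from \eqref{poisson}.
\end{proof}

Put $M(A)=\int_0^\pi D_*(A,\theta)^{-1}d\theta$. By \eqref{Dstar} we have $M'\le-M/A$, and
\begin{equation}\label{M}
M(A)\to+\infty,\qquad M'(A)\to-\infty\qquad\text{as }A\to0.
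\end{equation}

\begin{lemma}\label{lem.twist}
The function $V_0$ is not affine on any interval.
\end{lemma}

\begin{proof}
It is analytic on $(0,\infty)$, so it is enough to show that it is not affine on the whole half-line. If $\sigma_*=0$, then $V_0=\pi A^2$. If $\sigma_*\ne0$ and $\gamma_*=0$, then $V_0=\sigma_*(M-\pi)+\pi\rho_*A^2$ is unbounded near $0$.

Otherwise $\gamma_*\neq0$, so $\rho_*=0$ by \eqref{rho} and $|\sigma_*|=1$. If $\gamma_*=\infty$, then $V_0=\frac{\sigma_*}3\int_0^\pi(1-D_*)\,d\theta$, whose modulus grows faster than linearly. If $\gamma_*\ne0,\infty$, then $V_0$ is bounded and strictly monotone, by Lemma \ref{lem.cubic} and \eqref{Dstar}.
\end{proof}

\subsection{Invariant tori at small scales}

The place where we look for an invariant torus is chosen \emph{after} passing to the limit. For this reason no uniform lower bound on the twist is needed.

\begin{proposition}\label{prop.barrier}
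Assume the hypothesis of Theorem \ref{th1} a). For every small sequence and every $\bar a>0$, there are a compact interval $W\subset(0,\bar a)$ and a convergent subsequence along which $W\times\T^2$ contains a torus that is invariant under \eqref{reduced} and separates its two boundary components.
\end{proposition}

\begin{proof}
Pass to a convergent subsequence. Write $(2\pi\delta,\nu)=r\lambda$ with $r>0$ and $\lambda=(\lambda_1,\lambda_2)$ a unit vector. We may assume that $\lambda\to\lambda_*$.

\medskip\noindent\emph{Step 1: an integrable approximation.} The number $\int_0^1e^{-2\pi i\delta_*\tau}d\tau$ is not zero, since $|\delta_*|\le\frac12$. Let $\tilde V$ be obtained from $V$ by dividing $V_1$ by this number. Then
$$\int_0^1\tilde V(A,\chi-2\pi\delta\tau)\,d\tau\to V(A,\chi).$$
The computation of Proposition \ref{prop.return}, applied to the autonomous Hamiltonian $2\pi\delta A+\nu\tilde V$, now shows that
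\begin{equation}\label{approx}
T=\Phi^1_{r\mathcal N_\lambda}+o(\nu),\qquad \mathcal N_\lambda=\lambda_1A+\lambda_2\tilde V.
\end{equation}

Consider an annulus filled by level curves of $\mathcal N_{\lambda_*}$ that are graphs over $\chi$, and on which $\partial_A\mathcal N_{\lambda_*}\ne0$. Near it, $\mathcal N_\lambda$ has action-angle variables that depend analytically on $\lambda$ near $\lambda_*$. We take as action $y$ the mean of $A$ over the level curve. In these variables
$$\mathcal N_\lambda=\lambda_1y+\lambda_2\,\Omega(y,\lambda)$$
with $\Omega$ analytic. This is clear if $\lambda_{2*}\neq0$. If $\lambda_{2*}=0$ it holds because $\mathcal N_\lambda=\lambda_1y$ for $\lambda_2=0$. Averaging over a level curve shows that $\Omega(\cdot,\lambda_*)=V_0$ when $\lambda_{2*}=0$, and also when $V_1\equiv0$.

\medskip\noindent\emph{Step 2: the twist.} We claim that the annulus can be chosen in $\{0<A<\bar a\}$ and such that $\partial_y^2\Omega(y,\lambda_*)\ne0$ on it. If $\lambda_{2*}=0$ or $V_1\equiv0$, this follows from Lemma \ref{lem.twist}.

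In the remaining case $\delta=O(\nu)\to0$, $\mu_*<\infty$ and $\rho_*>0$. So $\mu_*$ is an integer $n\ge1$, $\gamma_*=0$, and $\tilde V=V$ is given by \eqref{resonant}. Up to a positive factor and an additive constant, $\mathcal N_{\lambda_*}$ equals
$$\mathcal N=\Delta A+\sigma_*M(A)+\Gamma(A,\chi),\qquad \Gamma=\pi\rho_*A^2\Big(1+\frac{\beta\cos(\chi-\chi_0)}{(1+A)^n}\Big),$$
where $\Delta=\lambda_{1*}/\lambda_{2*}$. By hypothesis $\beta<1$. Hence, for small $A$, the functions $\Gamma/A^2$ and $\partial_A\Gamma/A$ lie between two positive constants.

Together with \eqref{M}, this shows that $\partial_A\mathcal N\ne0$ for all small $A$. Indeed the dominant term is $\sigma_*M'$ if $\sigma_*\neq0$, it is $\Delta$ if $\sigma_*=0\neq\Delta$, and it is $\partial_A\Gamma$ otherwise. As $A\to0$, the function $\mathcal N$ tends uniformly to a limit $\bar c\in\{0,\pm\infty\}$. For $c$ in an open interval with endpoint $\bar c$, the level curves $\mathcal N=c$ near $A=0$ are therefore graphs. Their action $y(c)>0$ is analytic and tends to $0$ as $c\to\bar c$.

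The function $y(c)$ is not affine:
\begin{itemize}
\item If $\sigma_*\ne0$, then $\bar c$ is infinite, while $0<y(c)\to0$.
\item If $\sigma_*=0$, then $\bar c=0$, and averaging over the level curve gives $c=\Delta y+\langle\Gamma\rangle$. Here $\langle\Gamma\rangle>0$ and $\langle\Gamma\rangle/y\to0$ as $c\to0$. So $c/y$ is not constant.
\end{itemize}
Hence $y''(c)\neq0$ for values of $c$ arbitrarily close to $\bar c$. This proves the claim.

\medskip\noindent\emph{Step 3: the torus.} Take $W\subset(0,\bar a)$ such that the chosen closed annulus lies in the interior of $W\times\T$. The action-angle coordinates $(y,\psi)$ of $\mathcal N_\lambda$ converge on a fixed complex domain. In these coordinates \eqref{approx} reads
$$T(y,\psi)=\big(y+o(\nu),\ \psi-2\pi\delta-\nu\,\partial_y\Omega(y,\lambda_*)+o(\nu)\big).$$
By Theorem \ref{th.twist}, far enough in the sequence $T$ has an invariant essential curve in the annulus. Over one period of \eqref{reduced}, $A$ changes by $O(\nu)$. So the solutions issued from this curve stay in the interior of $W\times\T^2$. They form a torus that meets each section $\theta=\mathrm{const}$ in an essential curve, and this torus separates the boundary components.
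\end{proof}

\subsection{Concluding the proofs}

\begin{proof}[Proof of Theorem \ref{th1} a)]
Suppose that the origin is unstable. By Section \ref{sec.freeze}, there are $\bar a\in(0,\frac12)$, parameters satisfying \eqref{adm}, and orbits of $\cH$ that reach $a+J=2\bar a$ from initial points tending to the origin. Stop each orbit when it first does so.

By Lemma \ref{lem.apriori}, the data form a small sequence, and $a\ge\frac43\bar a-o(1)$ at the final points. Thus $A=a+o(1)$ goes from a value $o(1)$ to a value larger than $\bar a$. Let $W$ and a subsequence be given by Proposition \ref{prop.barrier}.

Far enough in the subsequence, each orbit has a segment on which $A$ stays in $W$ and goes from one endpoint of $W$ to the other. Since $a-A=o(1)$, this segment lies in the graph \eqref{graph}, hence in one solution curve of \eqref{reduced}. That curve crosses an invariant torus of \eqref{reduced}, which contradicts the uniqueness of solutions.
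\end{proof}

\begin{proof}[Proof of Theorem \ref{th1} b)]
Let $n$ and $t$ be as in the hypothesis. Take
$$s_{m+1}=(n-1)s_0,\qquad s_j=\frac{t_j}{1-t_j}\,s_0\quad(1\le j\le m),$$
and let $s_0\to0$. Then $s\to0$ and $\eps\to0$, while $\mu=n$ and $t$ are fixed. With $\ell=\ell'=e=0$ we get a convergent small sequence with $\sigma=\delta=0$ and $\rho=1$. Proposition \ref{prop.return} gives $T=\mathrm{id}+\nu X_V+o(\nu)$, where
$$V=\pi A^2\Big(1+\frac{\beta\cos(\chi-\chi_0)}{(1+A)^n}\Big),\qquad\beta>1.$$

Let $\bar a=\beta^{1/n}-1>0$. The curve
$$\cos(\chi-\chi_0)=-\frac{(1+A)^n}{\beta},\qquad \sin(\chi-\chi_0)<0,\qquad 0<A<\bar a,$$
lies in $\{V=0\}$, and $\partial_\chi V>0$ on it. So for every $A_0\in(0,\bar a/2)$, the flow of $X_V$ carries the point $P_0$ of this curve with $A=A_0$ to $A=\bar a/2$ in a finite time $\tau_0$. By the discrete Gronwall inequality, $T^j(P_0)-\Phi_V^{j\nu}(P_0)\to0$ uniformly for $0\le j\le\tau_0/\nu$.

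On the graph \eqref{graph} over $W=[A_0/2,\bar a]$ we have $K=O(\eps)$. Therefore
$$\dot\theta=\partial_a\cH=\eps\big(D+O(\eps)\big)>0,$$
and the flow of $\cH$ runs along the solutions of \eqref{reduced} in forward time.

Thus, for all small $s_0$, some orbit of $H$ starts with $a=A_0+o(1)$ and $J=A_0/(2n)$, and later reaches $a\ge\bar a/3$. Since $A_0$ and $s_0$ can be arbitrarily small while $\bar a$ is fixed, the origin is unstable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.main}]
Let $F_P$ be the polynomial \eqref{F} for the threshold $\kappa_P$. The equivalence follows from Theorems \ref{th1} and \ref{th2}. For fixed $m$ and $g$, the same $N$ and $Z$ serve for all $P$. By \eqref{kappa}, the coefficients of $\kappa_P$, and hence those of $F_P$, are polynomials in the coefficients of $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.undec}]
Apply Theorem \ref{th.M} to a recursively enumerable set $\mathcal E$ that is not recursive. Apply Theorem \ref{th.main} to $P(k,\cdot)$, with $m=10$ and a degree bound $g$ independent of $k$. Then $F(k,\cdot)=F_{P(k,\cdot)}$ is polynomial in $(k,q,p)$, and the origin is stable for $H_k$ exactly when $k\notin\mathcal E$. The complement of $\mathcal E$ is not recursively enumerable.
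\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Otherwise, given $k$, one could enumerate the proofs of ZFC until one of them settles the stability of $H_k$. This algorithm would contradict Theorem \ref{th.undec}.
\end{proof}

\end{document}
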